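\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Rn}{\mathcal R_n}
\newcommand{\hM}{\mathring M}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{The escape rate formula for typical smooth maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eckmann and Ruelle proposed that the rate of escape through a hole is the least difference between the sum of the positive Lyapunov exponents and the entropy, over invariant measures that avoid the hole. This is false for some maps. We study it for almost every $C^\infty$ map of a compact manifold, in any dimension, and for holes of any size subject to a mild regularity condition. There are three results: 1) for geometric potentials, the variational principle holds and equilibrium states exist whenever the pressure is positive, with no hyperbolicity assumption; 2) for volume itself, the formula holds unless the surviving mass is dominated by orbits that retrace themselves; 3) for partially hyperbolic maps with an arbitrary center, this alternative is excluded whenever the escape rate is less than half the strong expansion rate. In the last case the formula holds for small holes, and the equilibrium states accumulate on SRB measures as the hole shrinks.
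\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

An open dynamical system consists of a map $f$ of a manifold $M$ and a set $H$, the hole, at which orbits are stopped. Such systems model transient chaos and leakage from one part of a larger system to another; see \cite{DY}. Their first invariant is the exponential rate at which the volume $m$ of the set $\hM^n$ of $n$-step survivors decays. Eckmann and Ruelle \cite{ER} and Kantz and Grassberger \cite{KG} proposed the \emph{escape rate formula}
\begin{equation}\label{eq:ER}
\lim_{n\to\infty}\frac1n\log m(\hM^n)=\max_\nu\,\{h(\nu)-\Lambda(\nu)\}.
\end{equation}
Here $\nu$ ranges over invariant measures that avoid $H$, $h$ is entropy, and $\Lambda$ is the sum of the positive Lyapunov exponents.

The formula holds for uniformly hyperbolic survivor sets \cite{BR,You}, for Anosov maps with most holes \cite{DW}, and for systems with a Young tower on which the open transfer operator has a spectral gap \cite{BDM,DWY}. The inequality $\ge$ holds in great generality \cite{You,DWY}. The inequality $\le$ does not: Baladi, Bonatti and Schmitt \cite{BBS} gave a $C^\infty$ counterexample. Demers, Wright and Young \cite[Section 2.1]{DWY} point out that a general upper bound must therefore involve a notion of typical system, and they regard the problem as out of reach.

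Demers and Todd \cite{DT} studied open Manneville--Pomeau maps through the geometric potentials $-t\log|Df|$. They found a threshold $t^H$ at which the pressure on the survivor set reaches zero. For $t<t^H$ the open system behaves like a hyperbolic one, while beyond $t^H$ an orbit of zero entropy takes over. They suggested that this competition should govern nonuniformly hyperbolic open systems in general.

We show that, at the level of the variational principle, it governs almost every smooth map. The part of the neutral fixed point is played by orbits that retrace themselves.
\begin{itemize}
\item For $t<t^H$ the variational principle holds and equilibrium states exist. No hyperbolicity is assumed (Theorem~\ref{thm:t}).
\item For $t=1$, formula \eqref{eq:ER} holds unless such orbits account for the escape rate (Theorem~\ref{thm:one}).
\item If there is a strong unstable direction, they cannot do so when escape is slow, and in particular when the hole is small (Theorem~\ref{thm:ph} and Corollary~\ref{cor:small}).
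\end{itemize}
We do not prove \eqref{eq:ER} for all holes of all typical maps (see Remark~\ref{rem:open}), and we do not construct conditionally invariant measures.

The formula fails when surviving mass is focused, with exponential precision, onto a set that survives for a long time. Suppose that an orbit passes through a small region exactly once. A perturbation of $f$ in that region shifts the later part of the orbit and leaves the earlier part alone, so on average it destroys the focusing. We apply this at every time scale. Orbits with no such passage have little entropy and are counted separately.

Several ingredients have earlier sources. The case $t=0$ is Kozlovski's integral formula \cite{Koz}, and we use his consequence of Yomdin's theorem. That independent noise at each step forces Pesin's formula is due to Ledrappier and Young \cite{LY2}; here the same map is used at every step. Treating recurrent and nonrecurrent orbits separately in a prevalence argument is the scheme of Kaloshin and Hunt \cite{KH}. Sums of random bumps at all scales appear in \cite{Chu}, and encoding a repeat by a pointer is the idea of \cite{ZL}. For closed systems, the nearest results are those of Tsujii \cite{Tsu} on typical partially hyperbolic surface endomorphisms, of Burguet \cite{Bur} on surface diffeomorphisms, and the large deviation bounds of \cite{CYZ} under domination. The related question of the continuity of $\Lambda$ is studied in \cite{BLT}.

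Section~\ref{sec:basic} collects deterministic facts, and Section~\ref{sec:lower} proves the lower bound. The probabilistic argument is in Section~\ref{sec:split}, and the two main theorems follow in Section~\ref{sec:main}. Section~\ref{sec:ph} treats partially hyperbolic maps. Section~\ref{sec:example} describes an exceptional map.

\subsection{Class of maps}

Let $M\subset\mathbb R^q$ be a compact smooth manifold of dimension $d$ without boundary. Let $m$ be its normalized volume and $\pi$ the nearest point projection onto $M$. Fix a smooth $\omega:\mathbb R\to[0,1]$ with $\omega=1$ on $(-\infty,1]$ and $\omega=0$ on $[2,\infty)$. For $j\ge1$ let $\Gamma_j$ be a maximal $e^{-j}$-separated subset of $M$, and set
\[
\xi(x)=\sum_{j\ge1}e^{-j\sqrt{\log j}}\sum_{p\in\Gamma_j}\omega(e^j|x-p|)\,\zeta_{j,p},
\]
where the $\zeta_{j,p}$ are independent and uniform in $[-1,1]^q$. The bumps of each level have bounded overlap, so every derivative of $\xi$ has a deterministic bound.

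A property holds for \emph{almost every} $f$ if, for every $f_0\in C^\infty(M,M)$ and every sufficiently small $\ve_0>0$, it holds almost surely for
\[
f=\pi\circ(f_0+\ve_0\xi).
\]
This is a version of prevalence \cite{HSY}. Such maps are $C^\infty$-dense, and the notion restricts to any open class, such as the diffeomorphisms. Critical points are allowed.

We write $x_i=f^i(x)$, $S_n\vf(x)=\sum_{i<n}\vf(x_i)$, $\E_n(x)=\frac1n\sum_{i<n}\delta_{x_i}$ and
\[
J_n(x)=\max_{0\le u\le d}\|\wedge^uDf^n(x)\|\ge1 .
\]
The sequence $J_n$ is submultiplicative. Fix a deterministic $b\ge1$ such that $e^b$ bounds $J_1$ and the Lipschitz constant of $f$. Let $\M$ be the set of invariant probability measures. For $\nu\in\M$, the integrated sum of the positive exponents is $\Lambda(\nu)=\inf_k\frac1k\int\log J_k\,d\nu$. Put
\[
P_t(\nu)=h(\nu)-t\Lambda(\nu).
\]

\subsection{Introduction of holes}

A \emph{hole} is an open set $H\subset M$, possibly empty. For $O\subset M$ let $O^n=\bigcap_{i<n}f^{-i}O$, and let $\hM^n=(M\setminus H)^n$. For $t\in[0,1]$ define
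\[
Z^H_n(t)=\int_{\hM^n}J_n^{1-t}\,dm,\qquad p^H(t)=\sup\{P_t(\nu):\nu\in\M,\ \nu(H)=0\},
\]
and $t^H=\sup(\{0\}\cup\{t\in[0,1]:p^H(t)>0\})$. A measure attaining $p^H(t)$ is an \emph{equilibrium state}. Let $\overline\rho^H$ and $\underline\rho^H$ be the upper and lower limits of $\frac1n\log m(\hM^n)$.

We call $H$ \emph{regular} if, for all $t$, the value $p^H(t)$ is unchanged when we restrict to measures whose support misses $\overline H$. Suppose $(H_s)$ is \emph{nested}, meaning that $\overline{H_s}\subset H_{s'}$ for $s<s'$. Then all but countably many $H_s$ are regular. Indeed $p^{H_s}(t)$ is monotone in $s$ and Lipschitz in $t$, so it suffices to discard its discontinuities in $s$ for rational $t$. This device is from \cite{DW}.

A time $s<n$ is \emph{$\ell$-isolated in $[0,n)$} for $x$ if $|x_s-x_i|\ge e^{-\ell}$ for all $0\le i<n$ with $i\ne s$. Let $\Rn$ be the set of $x$ with fewer than $n^{0.9}$ times that are $\sqrt n$-isolated in $[0,n)$. These are the orbits that retrace themselves. Define
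\[
\varrho(O)=\limsup_{n\to\infty}\frac1n\log m(O^n\cap\Rn),\qquad
\varrho^H=\inf\{\varrho(O):O\supset M\setminus H\text{ open}\}.
\]

\subsection{Main results}

The lower bound holds for every map. It is a version of results in \cite{Prz,You,DWY}.

\begin{proposition}\label{prop:lower}
Let $f$ be any $C^\infty$ map and $t\in[0,1]$. Let $\nu$ be ergodic with support in an open set $O$, and let $\U$ be a weak neighborhood of $\nu$. Then
\[
\liminf_{n\to\infty}\frac1n\log\int_{O^n\cap\{\E_n\in\U\}}J_n^{1-t}\,dm\ge P_t(\nu).
\]
In particular $\liminf\frac1n\log Z_n^H(t)\ge p^H(t)$ for every regular hole.
\end{proposition}

In the next two theorems the exceptional set of maps depends neither on $H$ nor on $t$.

\begin{theorem}[The case $t<1$]\label{thm:t}
For almost every $f$, every hole $H$ and every $t\in(0,1)$,
\[
\limsup_{n\to\infty}\tfrac1n\log Z_n^H(t)\le\max\{p^H(t),0\}.
\]
If $H$ is regular and $t<t^H$, then the following hold.
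\begin{enumerate}
\item $\lim\frac1n\log Z^H_n(t)=p^H(t)$.
\item There is an ergodic equilibrium state.
\item If $\U$ is an open set containing all equilibrium states, then the points with $\E_n\notin\U$ contribute an exponentially small proportion of $Z^H_n(t)$.
\end{enumerate}
\end{theorem}

Let $m_{t,n}$ be the normalization of $J_n^{1-t}m$, a finite-time substitute for a conformal measure. Item (1), applied to $H$ and to the empty hole, gives $\frac1n\log m_{t,n}(\hM^n)\to p^H(t)-p^\emptyset(t)$. This is the form the variational principle takes in \cite{DT}. Chebyshev's inequality also gives a bound of Kantz--Grassberger type. For every hole and every $\lambda>0$,
\[
\limsup_{n\to\infty}\tfrac1n\log m\big(\hM^n\cap\{J_n\ge e^{\lambda n}\}\big)\le-(1-t^H)\lambda .
\]

\begin{theorem}[The case $t=1$]\label{thm:one}
For almost every $f$ and every hole $H$,
\[
\overline\rho^H\le\max\{p^H(1),\varrho^H\}.
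\]
If $H$ is regular and $\overline\rho^H>\varrho^H$, then items {\rm(1)--(3)} of Theorem~\ref{thm:t} hold for $t=1$. In particular the escape rate exists and is given by \eqref{eq:ER}.
\end{theorem}

We say that $f$ is \emph{partially hyperbolic with rate $\chi>0$} on a compact set $K$ if the following holds near $K$, for some Riemannian metric. There is a continuous splitting $TM=E\oplus F$, with $u=\dim E\ge1$, whose cones $\mathcal C=\{|v_F|\le|v_E|\}$ are strictly invariant. The map $Df$ expands vectors in $\mathcal C$ by at least $\lambda>1$, and volume on $u$-planes in $\mathcal C$ by at least $e^\chi$. Finally, $Df^n$ multiplies angles between such planes by at most $C\theta^n$, with $\theta<1$; this is automatic for diffeomorphisms. Nothing is assumed about the dynamics transverse to $\mathcal C$.

\begin{theorem}\label{thm:ph}
If $f$ is partially hyperbolic with rate $\chi$ on $M\setminus H$, then $\varrho^H\le-\chi/2$. Hence, for almost every $f$, formula \eqref{eq:ER} holds for every such hole that is regular and has $\overline\rho^H>-\chi/2$.
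\end{theorem}

\begin{corollary}[Small holes]\label{cor:small}
The following holds for almost every $f$. Let $U\neq\emptyset$ be compact, with $f(U)\subset\operatorname{int}U$ and $f$ partially hyperbolic on $U$. Let $z\in M$ and $H_s=(M\setminus U)\cup B(z,s)$. Then \eqref{eq:ER} holds for all but countably many sufficiently small $s$. As $s\to0$ the escape rate tends to zero, and every limit point $\mu$ of the corresponding ergodic equilibrium states satisfies $h(\mu)=\Lambda(\mu)>0$.
\end{corollary}

For diffeomorphisms, the last property says that $\mu$ is an SRB measure \cite{LY1}.

\begin{remark}\label{rem:open}
In a nested family, $\varrho^{H_s}\le\overline\rho^{H_{s'}}$ for $s'<s$. So for almost every $f$ and all but countably many $s$ we have the identity
\[
\overline\rho^{H_s}=\max\{p^{H_s}(1),\varrho^{H_s}\}.
\]
What remains of the conjecture for typical maps is therefore exactly the inequality $\varrho^H\le p^H(1)$. We do not know whether it holds in general.
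\end{remark}

\section{Basic pressure results}\label{sec:basic}

In this section $f$ is any $C^\infty$ map. The functions $h$ and $\Lambda$ are bounded and affine on $\M$, and are the integrals of their values on ergodic components. Both are upper semicontinuous; for $h$ this is Newhouse's theorem \cite{New,Buz}. Let $B_n(x,r)=\{y:|y_i-x_i|<r\text{ for }0\le i<n\}$.

\begin{lemma}\label{lem:yomdin}
For every $\ve>0$ there are $r,C>0$ such that $\int_{B_n(x,r)}J_n\,dm\le Ce^{\ve n}$ for all $x$ and $n$.
\end{lemma}

\begin{proof}
Yomdin's theorem \cite{Yom} (see also \cite{Buz,Koz}) gives $r$ with the following property. If $\sigma:[0,1]^u\to M$ ranges over a $C^\infty$-bounded family, then the $u$-volume of $f^n\circ\sigma$ restricted to $\sigma^{-1}B_n(x,r)$, counted with multiplicity, is at most $Ce^{\ve n}$. In a finite atlas, $\|\wedge^uDf^n\|$ is bounded by a constant times the sum of the Jacobians of $f^n$ along the coordinate $u$-planes. Apply Yomdin's theorem to these planes and integrate over the remaining coordinates.
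\end{proof}

The derivative can lose, over long times, expansion that it shows over short times. The following weights ignore such losses beyond time $N$. Let $J_n^{(N)}(x)$ be the minimum of $\prod_lJ_{n_l}(x_{s_l})$ over all partitions of $[0,n)$ into intervals $[s_l,s_l+n_l)$ with $n_l\le N$. For $\vf\in C(M)$ put
\[
G_n=e^{S_n\vf}J_n^{(N)}.
\]
Then $G_{n+n'}\le G_n\cdot G_{n'}\circ f^n$, and $J^{(N)}_n=J_n$ for $n\le N$.

\begin{lemma}\label{lem:G}
Given $\mu\in\M$, $\vf$, $N$ and $\ve>0$, there is a neighborhood $\U$ of $\mu$ such that for large $n$,
\[
\E_n(x)\in\U\quad\Longrightarrow\quad\log G_n(x)\ge n\big(\mu(\vf)+\Lambda(\mu)-\ve\big).
\]
\end{lemma}

\begin{proof}
Take a partition as above and $N'>N$. An interval of length $N'$ in $[0,n)$ consists of whole pieces of the partition and at most two partial ones. So $\log J_{N'}$ along it is at most $2bN$ plus the sum of $\log J_{n_l}$ over the whole pieces. Sum over a grid of such intervals and average over the $N'$ possible grids. Since $J\ge1$, we get
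\[
\log J_n^{(N)}\ge\tfrac1{N'}S_n(\log J_{N'})-2bNn/N'-bN'.
\]
Choose $N'$ with $2bN/N'<\ve/2$. The function $\log J_{N'}$ is continuous and has $\mu$-integral at least $N'\Lambda(\mu)$, and the lemma follows.
\end{proof}

Let $t\in(0,1]$ and $\kappa\in\mathbb R$. We call $\vf\in C(M)$ \emph{$(t,\kappa)$-admissible} if
\[
h(\nu)+t\nu(\vf)<0\quad\text{and}\quad t\Lambda(\nu)+t\nu(\vf)+\kappa<0\qquad\text{for all }\nu\in\M .
\]
By semicontinuity and compactness, this is an open condition on $\vf$. The first inequality says that $t\vf$ has negative topological pressure. By the semi-uniform subadditive ergodic theorem \cite{Sch}, the second gives $k_0$ with $t(S_{k_0}\vf+\log J_{k_0})\le-\kappa k_0$ everywhere. Hence there is $C_1\ge1$ such that
\begin{equation}\label{eq:sup}
G_n\le C_1e^{-\kappa n/t}\qquad\text{for all $n$ and all }N\ge k_0 .
\end{equation}
For $\mu\in\M$ define
\[
\Pi_{t,\kappa}(\mu)=\max\big\{aP_t(\nu)+(1-a)\kappa:\ \mu=a\nu+(1-a)\nu',\ a\in[0,1],\ \nu,\nu'\in\M\big\}.
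\]

\begin{lemma}\label{lem:dual}
The maximum is attained. If $y>\Pi_{t,\kappa}(\mu)$, then some $(t,\kappa)$-admissible $\vf$ satisfies $-t\mu(\vf)-t\Lambda(\mu)<y$.
\end{lemma}

\begin{proof}
Let $u_1=h$ and $u_2=t\Lambda+\kappa$, and let $c$ be a lower bound for both. The sets $\{(\nu,v):c\le v\le u_i(\nu)\}$ are compact and convex, so the convex hull $B$ of their union is compact. Since $\Lambda$ is affine, the largest $v$ with $(\mu,v)\in B$ is $\Pi_{t,\kappa}(\mu)+t\Lambda(\mu)$. Separate $(\mu,y+t\Lambda(\mu))$ from $B$ by the Hahn--Banach theorem. As $(\mu,c)\in B$, the separating functional can be written $v-\nu(\psi)$ with $\psi\in C(M)$. After adding a constant to $\psi$, we have $\nu(\psi)>u_i(\nu)$ for all $\nu$ and $i$, and $\mu(\psi)<y+t\Lambda(\mu)$. Take $\vf=-\psi/t$.
\end{proof}

Given $k\ge1$ and a grid of dyadic cubes in $\mathbb R^q$, the \emph{itinerary} $w_n(x)$ is the list of the cubes containing $x_i$, for those $i<n$ that are multiples of $k$.

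\begin{lemma}\label{lem:base}
Let $\vf$ be $(t,\kappa)$-admissible and $\ve>0$. For every small $r>0$ there are $k$, a grid of cubes of diameter at most $r$, and $C_2$, with the following properties. If $w_n(x)=w_n(y)$ then $|x_i-y_i|\le r$ for $i<n$, and
\[
\sum_w\Big(\int_{\{w_n=w\}}e^{S_n\vf}J_n\,dm\Big)^t\le C_2e^{3\ve n}\qquad\text{for all }n.
\]
\end{lemma}

\begin{proof}
Let $r$ be so small that Lemma~\ref{lem:yomdin} holds with radius $3r$, and $\vf$ varies by at most $\ve$ over distances $2r$. Take $k$ with $q\log2\le\ve k$, and cubes of diameter at most $re^{-bk}$. This gives the first property.

Let $r'$ be half the side of a cube and $Y$ a maximal $(n,r')$-separated set. Each nonempty set $\{w_n=w\}$ meets some $B_n(y,r')$ with $y\in Y$, and the integral over it is then at most $Ce^{2\ve n}e^{S_n\vf(y)}$. Each such ball meets at most $2^{q(n/k+1)}$ of these sets. Finally $\sum_{y\in Y}e^{tS_n\vf(y)}$ is bounded, because $t\vf$ has negative pressure.
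\end{proof}

\section{Proof of Proposition~\ref{prop:lower}}\label{sec:lower}

We first show that for $\nu$-almost every $x$ and every $r>0$,
\begin{equation}\label{eq:tube}
\liminf_{n\to\infty}\frac1n\log\int_{B_n(x,r)}J_n\,dm\ge0 .
\end{equation}
We use the Oseledets theorem for noninvertible matrices on the natural extension, with its Lyapunov norms \cite{FLQ,DF}. It gives, along almost every orbit, a splitting $E^u_i\oplus E_i^{cs}$ into the spaces of positive and of nonpositive exponents, and a constant $\lambda>1$. For each small $\ve>0$ it also gives norms with the following properties. The norm of a vector is the maximum of the norms of its two components. It differs from the Riemannian norm by a factor $e^{o(i)}$. The map $Df$ sends $E_i^u$ onto $E^u_{i+1}$, expanding by at least $\lambda$, and sends $E_i^{cs}$ into $E^{cs}_{i+1}$ with norm at most $e^\ve$. Take $\ve$ so small that $\lambda-\ve>e^\ve+\ve$.

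For large $n$ and $i<n$, write $f$ in exponential charts on the ball of radius $e^{-\ve n}$ at $x_i$. It is $Df(x_i)$ plus an $\ve/2$-Lipschitz map vanishing at $0$. Extend the latter to an $\ve$-Lipschitz map of the whole tangent space. The extended maps preserve the cone $|v^{cs}|\le|v^u|$ for differences of points, and expand $v^u$ in it. So their composition maps each plane $c+E^u_0$, $c\in E^{cs}_0$, onto a graph over $E_n^u$.

Let $\varsigma=e^{-4\ve n}$ and $|c|\le\varsigma$. Let $V_c$ be the set of $v_0\in c+E_0^u$ whose orbit $(v_i)$ has $|v_n^u|\le\varsigma$. If $v_i$ is in the cone, then $|v_i|\le|v^u_n|\le\varsigma$. If not, then no earlier iterate is in the cone, and $|v_i|\le(e^\ve+\ve)^i\varsigma\le e^{-2\ve n}$. So $(v_i)$ represents a true orbit, which starts in $B_n(x,r)$ for large $n$. The image of $V_c$ projects onto a ball of radius $\varsigma$ in $E^u_n$. By the area formula, the integral of $J_n$ over $V_c$ is at least $\varsigma^{\dim E^u}e^{-o(n)}$. (If $E^u=0$ this holds because $J_n\ge1$.) Integrating over $c$ gives $\varsigma^de^{-o(n)}$, and \eqref{eq:tube} follows on letting $\ve\to0$.

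Now fix $\ve>0$ and $k$ with $\frac1k\int\log J_k\,d\nu<\Lambda(\nu)+\ve/2$. Recall that $\log J_n\le\frac1kS_n(\log J_k)+2bk$. Take $r$ small and $n$ large. By the ergodic theorem, \eqref{eq:tube} and the Brin--Katok theorem \cite{BK}, the points $x\in\operatorname{supp}\nu$ with all of the following properties have measure at least $1/2$:
\begin{itemize}
\item $B_n(x,r)\subset O^n\cap\{\E_n\in\U\}$, and $J_n\le e^{n(\Lambda(\nu)+\ve)}$ on $B_n(x,r)$;
\item $\int_{B_n(x,r)}J_n\,dm\ge e^{-\ve n}$;
\item $\nu(B_n(x,2r))\le e^{-n(h(\nu)-\ve)}$.
\end{itemize}
A maximal $(n,2r)$-separated set of such points has at least $\frac12e^{n(h(\nu)-\ve)}$ elements. Their balls $B_n(x,r)$ are disjoint, and each contributes at least $e^{-n(t\Lambda(\nu)+2\ve)}$ to the integral of $J_n^{1-t}$. This proves the first assertion. The second follows by ergodic decomposition, with $O=M\setminus\overline H$. \qed

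\section{Splitting orbits at isolated points}\label{sec:split}

From now on $f=\pi\circ(f_0+\ve_0\xi)$ is random. Fix a countable dense set $\mathcal D\subset C(M)$. Let $\mathcal O$ be the family of finite unions of balls from a countable base of $M$.

\subsection{One junction}

A nonnegative bounded function of $x$ is \emph{local of length $n$} if it is a fixed Borel function of $(x_i,Df(x_i))_{0\le i<n}$. An example is $G_n$.

\begin{lemma}\label{lem:junction}
There is $C$ with the following property. Let $t\in(0,1]$, $0\le s<n$, $\ell\ge2$ and $T>0$. Let $(\Phi_\alpha)$ and $(\Psi_\beta)$ be finite families of local functions of lengths $s$ and $n-s-1$. Let $I$ be the set of $x$ for which $s$ is $\ell$-isolated in $[0,n)$. Then with probability at least $1-e^{-T}$,
\[
\sum_{\alpha,\beta}\Big(\int_I\Phi_\alpha\cdot\Psi_\beta\circ f^{s+1}\,dm\Big)^t\le e^{T+C\ell\sqrt{\log\ell}}\sum_\alpha\Big(\int\Phi_\alpha\,dm\Big)^t\sum_\beta\Big(\int\Psi_\beta\,dm\Big)^t .
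\]
\end{lemma}

\begin{proof}
Let $j=\lceil\ell\rceil+2$. For $p\in\Gamma_j$ let $B_p$ be the closed ball of radius $2e^{-j}$ about $p$. Let $\Phi^p_\alpha$ be $\Phi_\alpha$ restricted to the points with $x_0,\dots,x_{s-1}\notin B_p$ and $|x_s-p|\le e^{-j}$. Let $\Psi_\beta^p$ be $\Psi_\beta$ restricted to the points whose first $n-s-1$ positions avoid $B_p$. If $x\in I$, then for some $p$ we have $|x_s-p|\le e^{-j}$, and no other $x_i$ with $i<n$ lies in $B_p$. Since $y\mapsto y^t$ is subadditive, the left side is at most $\sum_pX_p$, where
\[
X_p=\sum_{\alpha,\beta}\Big(\int\Phi^p_\alpha\cdot\Psi^p_\beta\circ f^{s+1}\,dm\Big)^t .
\]

Fix $p$ and condition on all the coefficients of $\xi$ except $\zeta_{j,p}$. This determines $f$ outside $B_p$. So it determines the functions $\Phi_\alpha^p$ and $\Psi^p_\beta$, and the point $x_s$ wherever $\Phi^p_\alpha\neq0$. For such $x$, the vector $\xi(x_s)$ is uniform on a cube of side $2e^{-j\sqrt{\log j}}$. As $\pi$ is a submersion, $x_{s+1}$ has a density with respect to $m$ bounded by $K=C'e^{qj\sqrt{\log j}}$, where $C'\ge1$ depends only on $M$ and $\ve_0$. By Fubini's theorem and Jensen's inequality, the conditional expectation of $X_p$ is at most $KV_p$, where
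\[
V_p=\sum_\alpha\Big(\int\Phi^p_\alpha\,dm\Big)^t\sum_\beta\Big(\int\Psi^p_\beta\,dm\Big)^t .
\]
By Markov's inequality, with probability at least $1-e^{-T}$ we have $X_p\le e^T(\#\Gamma_j)KV_p$ for every $p$. Each $V_p$ is at most the product of sums in the statement, and $\#\Gamma_j=O(e^{dj})$.
\end{proof}

\subsection{The case $t=1$}

\begin{proposition}\label{prop:one}
Almost surely the following holds. Let $O\in\mathcal O$ and $\kappa>\varrho(O)$, let $\vf\in\mathcal D$ be $(1,\kappa)$-admissible, and let $\ve>0$. If $N$ is large enough, then $\int_{O^n}G_n\,dm\le e^{4\ve n}$ for all $n\ge N$.
\end{proposition}

\begin{proof}
Fix $O$ and $\vf$, and write $W_n=\int_{O^n}G_n\,dm$. If $x\notin\Rn$ and $n$ is large, then $x$ has a $\sqrt n$-isolated time $s$ such that $s$ and $s'=n-1-s$ are both at least $n^{0.9}/3$. Moreover $G_n\le(\sup G_1)\,G_s\cdot G_{s'}\circ f^{s+1}$. Apply Lemma~\ref{lem:junction} with $t=1$ and $\ell=T=\sqrt n$, for every $s<n$ and $N<n$. By the Borel--Cantelli lemma there is almost surely $n_0$ such that for all $n\ge n_0$ and $N<n$,
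\begin{equation}\label{eq:rec}
W_n\le\int_{O^n\cap\Rn}G_n\,dm+e^{n^{0.6}}\max\big\{W_sW_{s'}:\ s+s'=n-1,\ s,s'\ge n^{0.9}/3\big\}.
\end{equation}
This event involves only the countably many pairs $(O,\vf)$.

Now let $\kappa$ and $\ve$ be as in the statement, and take $N\ge n_0$ large. We prove by induction that
\[
\log W_n\le4\ve n-n^{0.8}\qquad\text{for }n\ge N^{0.8}.
\]
For $n\le N$ this follows from Lemma~\ref{lem:base}. Let $n>N$. By \eqref{eq:sup} and $\kappa>\varrho(O)$, the first term in \eqref{eq:rec} is at most $C_1$. In the second term, the induction hypothesis applies to $s$ and $s'$. If $s\le s'$, concavity gives $(s+s')^{0.8}\le s'^{\,0.8}+0.8\,s^{0.8}$. Hence $s^{0.8}+s'^{\,0.8}\ge n^{0.8}+n^{0.7}$ for large $n$. Each term in \eqref{eq:rec} is therefore at most $\frac12\exp(4\ve n-n^{0.8})$.
\end{proof}

\subsection{The case $t<1$}

Here orbits that retrace themselves cannot be discarded. We instead cut every orbit into blocks, nearly all of which either begin at an isolated point or copy an earlier stretch. Put $Q=\lceil\log n\rceil$. Given $L$, call a time $i<n$ \emph{old} if $|x_i-x_{i'}|<e^{-LQ^3}$ for some $i'<i$. Call it \emph{free} if it is $(L/Q+\log2)$-isolated in $[0,\min\{n,i+L\})$.

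\begin{lemma}\label{lem:scale}
For $n$ large in terms of $b$, and for every $x$, there are $L\in[n^{0.6},n^{0.7}]$ and a residue class modulo $L$ in which at most $n/(L\sqrt{\log n})$ times are neither old nor free.
\end{lemma}

\begin{proof}
Let $\ell_i=\max_{i'<i}\log(1/|x_i-x_{i'}|)$, with $\ell_0=-\infty$. Then $\ell_{i+1}\ge\ell_i-b$. Let $A=\lfloor\log n/(50\log Q)\rfloor$, and consider the values $L=\lceil n^{0.6}\rceil Q^{4\sigma}$, $0\le\sigma<A$. They are at most $n^{0.7}$, and their bands $(L/Q,LQ^3]$ are disjoint. Choose $L$ whose band contains $\ell_i$ for at most $n/A$ times $i$. Call $i$ \emph{new} if $\ell_i\le L/Q$. Every time is new, in the band, or old.

Suppose $i$ is new and not free. Then it has a partner $i'\in(i,i+L)$ with $|x_i-x_{i'}|<\frac12e^{-L/Q}$, and $i'$ is not new.New points are $e^{-L/Q}$-separated, so distinct $i$ have distinct partners. Hence at most $n/A$ such $i$ have a partner in the band.

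If the partner is old, then none of the $LQ^2$ times after it is new, once $Q\ge b+1$. So $i$ is among the $L$ times before a maximal run of non-new times that has length at least $LQ^2$ or ends at $n-1$. There are at most $n/Q^2+L$ such $i$.

In all, at most $2n/A+n/Q^2+L\le n/\sqrt{\log n}$ times are neither old nor free. Choose the residue class containing the fewest.
\end{proof}

\begin{proposition}\label{prop:t}
Almost surely the following holds. Let $t\in(0,1)$ be rational, let $\vf\in\mathcal D$ be $(t,0)$-admissible, and let $\ve>0$. If $N$ is large enough, then for each $n\ge N$ there is a finite Borel partition of $M$ into sets $A$ such that
\[
\int_AJ_n\,dm\le Ce^{\ve n}\quad\text{for each }A,\qquad\sum_A\Big(\int_AG_n\,dm\Big)^t\le e^{4\ve n}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: codes.} Fix $t$, $\vf$, an integer $k$, a dyadic grid, and a large $N$. We define a code $c_n(x)$ that depends only on $x_0,\dots,x_{n-1}$ and takes finitely many values. For $n\le N$ it is the itinerary $w_n(x)$. For $n>N$, take the first $L$ and residue class given by Lemma~\ref{lem:scale}. Consider the blocks $[i,i+L)\subset[0,n)$ with $i$ in that class, and call a block free or old if $i$ is. The code records:
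\begin{itemize}
\item $L$, the class, and which blocks are free and which are old;
\item for each old block, the first $i'<i$ witnessing that $i$ is old;
\item for each free block, the cube containing $x_i$, and the code $c_{L-1}(x_{i+1})$;
\item the cube containing $x_i$ for each time $i$ outside the free and old blocks.
\end{itemize}
Let $R_n=\sum_c\big(\int_{\{c_n=c\}}G_n\,dm\big)^t$.

\emph{Step 2: the almost sure event.} Let $n>N$ and $L\in[n^{0.6},n^{0.7}]$. Let $i_1<\dots<i_g\le n-L$ lie in one class modulo $L$. Set
\[
Y(i_1,\dots,i_g)=\sum_{\gamma_1,\dots,\gamma_g}\Big(\int\prod_{l\le g}1_{\{i_l\text{ free}\}}\cdot\big(G_{L-1}1_{\{c_{L-1}=\gamma_l\}}\big)\circ f^{i_l+1}\,dm\Big)^t,
\]
with $Y(\emptyset)=1$. The product over $l<g$ is local of length $i_g$. Apply Lemma~\ref{lem:junction} with $s=i_g$, total length $i_g+L$, $\ell=L/Q+\log2$ and $T=L/\sqrt{\log n}$. It gives
\begin{equation}\label{eq:Y}
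Y(i_1,\dots,i_g)\le e^{CL/\sqrt{\log n}}\,Y(i_1,\dots,i_{g-1})\,R_{L-1},
\end{equation}
except with probability $\exp(-n^{0.6}/\sqrt{\log n})$. For given $n$ there are at most $n^32^{n^{0.4}}$ choices of $N$, $L$ and $(i_l)$. So almost surely \eqref{eq:Y} holds for all of them once $n$ is large. We intersect these events over the countably many choices of $t$, $\vf$, $k$ and the grid.

\emph{Step 3: the diameter of a code.} Now let $\vf$ be admissible and $\ve>0$. Choose $r$, $k$ and the grid by Lemma~\ref{lem:base}, with $r$ so small that Lemma~\ref{lem:yomdin} holds with radius $3r$. Take $N$ large. Let $r_n$ be the supremum of $|x_i-y_i|$ over $i<n$ and all $x,y$ with $c_n(x)=c_n(y)$. Then $r_n\le r$ for $n\le N$. In an old block we have $|x_{i+j}-x_{i'+j}|\le e^{bL-LQ^3}\le e^{-L}$ for $j<L$, and likewise for $y$. Following pointers back at most $n$ times, we find $r_n\le\max\{r,\max_{n'<n}r_{n'}\}+2ne^{-n^{0.6}}$ for $n>N$. Thus $r_n\le2r$ for all $n$, and the sets $A=\{c_n=c\}$ satisfy the first assertion.

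\emph{Step 4: induction.} Let $n>N$, and suppose that the free blocks of $x$ begin at $i_1<\dots<i_g$. By \eqref{eq:sup} with $\kappa=0$,
\[
G_n(x)\le C_1^{g+1}\prod_{l\le g}G_{L-1}(x_{i_l+1}).
\]
At most $n/\sqrt{\log n}+2L+n/L$ cubes are recorded directly. So the part of the code other than the $c_{L-1}(x_{i_l+1})$ takes at most $\exp(Cn/\sqrt{\log n})$ values. Iterating \eqref{eq:Y} gives
\[
R_n\le e^{C'n/\sqrt{\log n}}\max_{n^{0.6}\le L\le n^{0.7}}\max\{1,R_{L-1}\}^{n/L},
\]
with $C'$ independent of $N$. We claim that $\frac1n\log R_n\le4\ve-(\log n)^{-1/3}$ for $n\ge\sqrt N$. The right side is positive for such $n$. For $n\le N$ the claim follows from Lemma~\ref{lem:base}. For $n>N$, the last display and the induction hypothesis give
\[
\tfrac1n\log R_n\le C'(\log n)^{-1/2}+4\ve-(0.7\log n)^{-1/3}\le4\ve-(\log n)^{-1/3}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{thm:t} and \ref{thm:one}}\label{sec:main}

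For a probability measure $\mu$ on $M$ and an open set $O$, define
\[
\Z_{t,O}(\mu)=\inf_{\U\ni\mu}\limsup_{n\to\infty}\frac1n\log\int_{O^n\cap\{\E_n\in\U\}}J_n^{1-t}\,dm ,
\]
where $\U$ ranges over open sets. This function is upper semicontinuous, and equals $-\infty$ off $\M$. Both theorems follow from a large deviation bound.

\begin{theorem}\label{thm:ld}
For almost every $f$ and all $\mu\in\M$:
\begin{enumerate}
\item[(a)] $\Z_{t,M}(\mu)\le\Pi_{t,0}(\mu)$ for all $t\in(0,1)$;
\item[(b)] $\Z_{1,O}(\mu)\le\Pi_{1,\kappa}(\mu)$ for all $O\in\mathcal O$ and $\kappa>\varrho(O)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Both sides of (a) are Lipschitz in $t$, so we may take $t$ rational. Let $\vf\in\mathcal D$ be $(t,0)$-admissible and $\ve>0$. Choose $N$ by Proposition~\ref{prop:t}, and then $\U$ by Lemma~\ref{lem:G}. Put $E_n=\{\E_n\in\U\}$ and $v=\mu(\vf)+\Lambda(\mu)$. For large $n$, H\"older's inequality gives
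\[
\int_{E_n}J_n^{1-t}\,dm\le\sum_A\Big(\int_AJ_n\,dm\Big)^{1-t}m(A\cap E_n)^t\le Ce^{\ve n}e^{-nt(v-\ve)}\sum_A\Big(\int_AG_n\,dm\Big)^t .
\]
Hence $\Z_{t,M}(\mu)\le-tv+6\ve$. Let $\ve\to0$. Since admissibility is an open condition and $\mathcal D$ is dense, (a) follows from Lemma~\ref{lem:dual}.

For (b), take $\vf\in\mathcal D$ that is $(1,\kappa)$-admissible. Proposition~\ref{prop:one} and Lemma~\ref{lem:G} give $m(O^n\cap E_n)\le e^{-n(v-\ve)}e^{4\ve n}$, and we conclude in the same way.
\end{proof}

Let $H$ be a hole and $K=M\setminus H$. If $t<1$, take $O=M$ and $\kappa=0$. If $t=1$, take any $\kappa>\varrho^H$; by compactness there is $O\in\mathcal O$ with $K\subset O$ and $\varrho(O)<\kappa$.

Let $\mathcal F$ be a closed set of probability measures on $K$. Covering $\mathcal F$ by finitely many neighborhoods gives
\begin{equation}\label{eq:cover}
\limsup_{n\to\infty}\frac1n\log\int_{\hM^n\cap\{\E_n\in\mathcal F\}}J_n^{1-t}\,dm\le\max_{\mu\in\mathcal F}\Z_{t,O}(\mu).
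\end{equation}
If $\mu(K)=1$ and $\mu=a\nu+(1-a)\nu'$ with $a>0$, then $\nu(K)=1$. So $\Pi_{t,\kappa}(\mu)\le\max\{p^H(t),\kappa\}$ for invariant $\mu$ on $K$. Taking for $\mathcal F$ all probability measures on $K$, we obtain the first assertion of each theorem.

Now let $H$ be regular. If $t<t^H$, then $p^H(t)>0=\kappa$. If $t=1$ and $\overline\rho^H>\varrho^H$, then $p^H(1)\ge\overline\rho^H$, and we may choose $\kappa<p^H(1)$. In both cases item (1) follows from the upper bound and Proposition~\ref{prop:lower}.

Since $\kappa<p^H(t)$, an invariant measure $\mu$ on $K$ can have $\Pi_{t,\kappa}(\mu)\ge p^H(t)$ only if $a=1$ and $\mu$ is an equilibrium state. By item (1) and \eqref{eq:cover}, some $\mu$ on $K$ has $\Z_{t,O}(\mu)\ge p^H(t)$. It is therefore an equilibrium state, and so is almost every one of its ergodic components. This is item (2).

Finally, let $\mathcal F$ be the set of probability measures on $K$ outside $\U$. Then $\Z_{t,O}<p^H(t)$ at each point of $\mathcal F$, and so also at the maximum in \eqref{eq:cover}. This is item (3). \qed

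\section{Proofs of Theorem~\ref{thm:ph} and Corollary~\ref{cor:small}}\label{sec:ph}

Let $O$ be a small neighborhood of the set on which $f$ is partially hyperbolic. Cover $O$ by finitely many boxes, each smoothly foliated by $u$-discs tangent to $\mathcal C$. By Fubini's theorem it suffices to estimate volumes, uniformly, on such a disc $D$, which we extend slightly beyond its box. Let $d_i$ be the path metric on $D$ pulled back by $f^i$, and $D_i(y,r)$ the corresponding ball.

We use the standard geometry of discs in an expanding cone field; see \cite[Section 2]{ABV}. There are $r_0,C_3>0$ such that for $y\in O^{i+1}$ and $x,x'\in D_i(y,r_0)$:
\begin{enumerate}
\item[(U1)] $d_{i'}(x,x')\le\lambda^{i'-i}d_i(x,x')$ for $i'\le i$;
\item[(U2)] $C_3^{-1}|x_i-x'_i|\le d_i(x,x')\le C_3|x_i-x_i'|$;
\item[(U3)] the Jacobians of $f^i|_D$ at $x$ and $x'$ agree up to a factor $C_3$.
\end{enumerate}
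Here (U2) holds because the image is a Lipschitz graph, and (U3) follows from (U1) and the contraction of angles. In particular, for $r\le r_0$, the volume of $D_i(y,r)$ is comparable to $r^u$ divided by the Jacobian at $y$.

\subsection{Proof of Theorem~\ref{thm:ph}}

Let $x\in\Rn$ and $\delta=e^{-\sqrt n}$. Call $i$ \emph{repeated} if $|x_i-x_{i'}|<2\delta$ for some $i'<i$. Points at unrepeated times are $2\delta$-separated. An unrepeated time that is not isolated has a partner at distance less than $\delta$. This partner comes later and is repeated, and distinct such times have distinct partners. So at least $(n-n^{0.9})/2$ times are repeated.

Let $L=\lfloor\sqrt n/(2b)\rfloor$ and $g=\lfloor(n-n^{0.9})/(2L)\rfloor-1$. Some class modulo $L$ contains repeated times $T_1<\dots<T_g<n-L$, with witnesses $T'_j<T_j$. There are at most $n^{2g}=e^{o(n)}$ such patterns. Fix one, and fix a small $r>0$. Let $E_j$ be the set of $x\in D\cap O^n$ with $|x_{T_l}-x_{T_l'}|<2\delta$ for all $l\le j$. Put
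\[
\widehat E_j=\bigcup_{y\in E_j}D_{T_j+L}(y,r),\qquad\widehat E_0=D .
\]
We claim that $\vol\widehat E_j\le Ce^{-\chi L}\vol\widehat E_{j-1}$.

Let $Y\subset E_j$ be a maximal $r$-separated set for $d_{T_j}$. The balls $D_{T_j}(y,r/2)$, $y\in Y$, are disjoint, and by (U1) they lie in $\widehat E_{j-1}$. Let $y\in Y$ and $x\in E_j\cap D_{T_j}(y,r)$. Then $|x_i-y_i|\le C_3r$ for $i\le T_j$. For $T_j\le i\le T_j+L$ and $i'=i-(T_j-T_j')$, we have
\[
|x_i-y_i|\le|x_{i'}-y_{i'}|+4e^{-\sqrt n/2}.
\]
So $|x_i-y_i|\le2C_3r$ for all $i\le T_j+L$, when $n$ is large. One iterate multiplies $d_i$ by a bounded factor, so for small $r$ induction on $i$ and (U2) give $d_i(x,y)\le2C_3^2r$ for these $i$. Hence $\widehat E_j$ is covered by the balls $D_{T_j+L}(y,3C_3^2r)$, $y\in Y$. By (U3), each has volume at most $Ce^{-\chi L}\vol D_{T_j}(y,r/2)$. This proves the claim.

It follows that $\vol E_g\le C(Ce^{-\chi L})^g=e^{-\chi n/2+o(n)}$. Summing over patterns gives $\varrho(O)\le-\chi/2$. The second assertion follows from Theorem~\ref{thm:one}. \qed

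\subsection{Proof of Corollary~\ref{cor:small}}

We first show that $\underline\rho^{H_s}\to0$ as $s\to0$. Take discs $D$ in $\operatorname{int}U$, away from $z$. Fix $r\ll r_0$, then a large $N$, and then $s\ll r/N$. Consider a ball $B=D_T(y,r)$ and its half $B'=D_T(y,r/2)$. Call $x\in B'$ \emph{safe} if
\[
|x_i-z|>s+C_3r\lambda^{i-T-N}\qquad\text{for }T<i\le T+N .
\]
By (U1) and (U2), the ball $D_{T+N}(x,r)$ about a safe point avoids $B(z,s)$ at these times.

For each such $i$, cover $B'$ by $d_i$-balls of radius $\varsigma_i=\frac12\min\{r_0,r\lambda^{i-T}\}$ centered on a maximal $\varsigma_i$-separated set. They lie in $B$, and their total volume is at most $C\vol B$. By (U2) and (U3), the points that violate the inequality at time $i$ fill a proportion at most $C(s+r\lambda^{i-T-N})/\varsigma_i$ of each. Summing over $i$, the unsafe points fill a proportion at most
\[
C\big(Ns/r+N\lambda^{-N}+r/r_0\big)
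\]
of $B'$. By our choices this is less than $1/2$.

Take a maximal $2r$-separated set of safe points for $d_{T+N}$. The balls $D_{T+N}(x,r)$ about them are disjoint and lie in $B$. By (U3) they fill a proportion at least $c$ of $B$, where $c>0$ is independent of $N$ and $s$. Iterating gives $\underline\rho^{H_s}\ge\frac1N\log c$ for small $s$. Since $N$ is arbitrary, $\underline\rho^{H_s}\to0$.

Invariant measures on $U$ are supported in $f(U)\subset\operatorname{int}U$. So, just as for nested families, all but countably many $H_s$ are regular. Theorem~\ref{thm:ph} now gives \eqref{eq:ER} for those with $s$ small.

Let $\nu_s$ be ergodic equilibrium states, so that $P_1(\nu_s)\to0$, and let $\mu$ be a limit point. Take $O\in\mathcal O$ containing $U$ with $\varrho(O)\le-\chi/2$. By Proposition~\ref{prop:lower}, $\Z_{1,O}(\nu_s)\ge P_1(\nu_s)$. By semicontinuity, $\Z_{1,O}(\mu)\ge0$. Theorem~\ref{thm:ld}(b) then gives $\Pi_{1,-\chi/4}(\mu)\ge0$. Since $P_1\le0$ on $\M$ by Ruelle's inequality, this forces $a=1$ and $P_1(\mu)=0$. Finally $\Lambda(\mu)\ge\chi$. \qed

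\section{An exceptional map}\label{sec:example}

The words ``almost every'' cannot be removed from Theorems~\ref{thm:t} and \ref{thm:one}, or from the second assertion of Theorem~\ref{thm:ph}. Let $g$ be a smooth circle map with $g(y)=2y$ on a small interval $I_0=[-a,a]$. Let $g\equiv0$ on a closed interval $I_1$ disjoint from $[-2a,2a]$. On the two-torus put $f(x,y)=(kx,g(y))$, with $k$ a large integer, and let $H$ be the complement of $\{y\in I_0\cup I_1\}$.

Every invariant measure that avoids $H$ lives on the circle $y=0$. So $H$ is regular, and
\[
p^H(t)=(1-t)\log k-t\log2 .
\]
The map is partially hyperbolic with rate $\log k$. All points with $y\in I_1$ survive forever, and they have $J_n=k^n$. Hence $Z_n^H(t)\ge c\,k^{(1-t)n}$, and the variational principle fails for every $t\in(0,1]$. Here a set of positive volume is focused onto a repeller in one step, at a place that its orbits never visit again. This is exactly what Lemma~\ref{lem:junction} rules out for typical maps.

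\begin{thebibliography}{DWY}

\bibitem[ABV]{ABV} J.F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000).
\bibitem[BBS]{BBS} V. Baladi, C. Bonatti, B. Schmitt, \emph{Abnormal escape rates from nonuniformly hyperbolic sets}, Ergodic Theory Dynam. Systems 19 (1999).
\bibitem[BR]{BR} R. Bowen, D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).
\bibitem[BK]{BK} M. Brin, A. Katok, \emph{On local entropy}, Lecture Notes in Math. 1007, Springer, 1983.
\bibitem[BDM]{BDM} H. Bruin, M. Demers, I. Melbourne, \emph{Existence and convergence properties of physical measures for certain dynamical systems with holes}, Ergodic Theory Dynam. Systems 30 (2010).
\bibitem[Bur]{Bur} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024).
\bibitem[BLT]{BLT} D. Burguet, G. Liao, Y. Tong, \emph{Entropic continuity of Lyapunov exponents in arbitrary dimension}, arXiv:2611.34165.
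\bibitem[Buz]{Buz} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997).
\bibitem[Chu]{Chu} V. Chulaevsky, \emph{Anderson localization for generic deterministic operators}, J. Funct. Anal. 262 (2012).
\bibitem[CYZ]{CYZ} S. Crovisier, D. Yang, J. Zhang, \emph{Empirical measures of partially hyperbolic attractors}, Comm. Math. Phys. 375 (2020).
\bibitem[DT]{DT} M. Demers, M. Todd, \emph{Slow and fast escape for open intermittent maps}, Comm. Math. Phys. 351 (2017).
\bibitem[DW]{DW} M. Demers, P. Wright, \emph{Behaviour of the escape rate function in hyperbolic dynamical systems}, Nonlinearity 25 (2012).
\bibitem[DWY]{DWY} M. Demers, P. Wright, L.-S. Young, \emph{Entropy, Lyapunov exponents and escape rates in open systems}, Ergodic Theory Dynam. Systems 32 (2012).
\bibitem[DY]{DY} M. Demers, L.-S. Young, \emph{Escape rates and conditionally invariant measures}, Nonlinearity 19 (2006).
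\bibitem[DF]{DF} D. Dragi\v cevi\'c, G. Froyland, \emph{H\"older continuity of Oseledets splittings for semi-invertible operator cocycles}, Ergodic Theory Dynam. Systems 38 (2018).
\bibitem[ER]{ER} J.-P. Eckmann, D. Ruelle, \emph{Ergodic theory of chaos and strange attractors}, Rev. Modern Phys. 57 (1985).
\bibitem[FLQ]{FLQ} G. Froyland, S. Lloyd, A. Quas, \emph{Coherent structures and isolated spectrum for Perron--Frobenius cocycles}, Ergodic Theory Dynam. Systems 30 (2010).
\bibitem[HSY]{HSY} B. Hunt, T. Sauer, J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem[KH]{KH} V. Kaloshin, B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).
\bibitem[KG]{KG} H. Kantz, P. Grassberger, \emph{Repellers, semi-attractors, and long-lived chaotic transients}, Phys. D 17 (1985).
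\bibitem[Koz]{Koz} O. Kozlovski, \emph{An integral formula for topological entropy of $C^\infty$ maps}, Ergodic Theory Dynam. Systems 18 (1998).
\bibitem[LY1]{LY1} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms, Part I}, Ann. of Math. 122 (1985).
\bibitem[LY2]{LY2} F. Ledrappier, L.-S. Young, \emph{Entropy formula for random transformations}, Probab. Theory Related Fields 80 (1988).
\bibitem[New]{New} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989).
\bibitem[Prz]{Prz} F. Przytycki, \emph{An upper estimation for topological entropy of diffeomorphisms}, Invent. Math. 59 (1980).
\bibitem[Sch]{Sch} S. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations 148 (1998).
\bibitem[Tsu]{Tsu} M. Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).
\bibitem[Yom]{Yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).
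\bibitem[You]{You} L.-S. Young, \emph{Some large deviation results for dynamical systems}, Trans. Amer. Math. Soc. 318 (1990).
\bibitem[ZL]{ZL} J. Ziv, A. Lempel, \emph{A universal algorithm for sequential data compression}, IEEE Trans. Inform. Theory 23 (1977).

\end{thebibliography}

\end{document}
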